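\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\dt}{\Delta t}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Vh}{\underline V^h}

\begin{document}
\title{Error bounds through singularities for finite element\\
approximations of curve shortening flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that two classical finite element schemes for curve shortening flow,
due to Dziuk and to Deckelnick and Dziuk, converge for all times and through all
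singularities. The initial curve is an arbitrary closed Lipschitz curve in
$\bR^d$. The error is the least area of a homotopy between the computed polygon
and the flow, continued past its singularities in the manner of Altschuler and
Grayson. For Dziuk's scheme the error is $O(h+\sqrt{\dt})$, uniformly in time,
and this order is optimal in the given class of data. For the second scheme the
same bound holds up to a logarithmic factor. Both schemes are used in their
standard mass lumped form, without stabilization or remeshing, on arbitrary
partitions and with arbitrary time steps.
\end{abstract}

\noindent{\bf Key words.} curve shortening flow; singularities; finite elements;
error analysis; arbitrary codimension

\noindent{\bf AMS subject classifications.} 65M60, 65M12, 65M15, 53E10

\section{Introduction}

This paper is concerned with what parametric finite element schemes for curve
shortening flow compute once the flow has become singular. A family of closed
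curves $\Gamma(t)\subset\bR^d$, $d\geq2$, follows this $L^2$--gradient flow of
the length $L$ if its normal velocity equals its curvature vector,
\begin{equation}\label{eq:csf}
\mathcal V_{nor}=\varkappa\quad\text{on }\Gamma(t).
\end{equation}
Embedded plane curves stay smooth until they shrink to a point \cite{GH,Gr}.
Immersed curves need not: a small loop contracts to a cusp in finite time
\cite{An}. Altschuler and Grayson \cite{AG} continued plane curves past such
events by lifting them to space curves of small pitch, called ramps. Global weak
solutions in every codimension were constructed by Deckelnick \cite{De97}, and
Perelman \cite{Pe} estimated the least area of an annulus between two evolving
ramps.

Let $\Gamma(t)=x(I,t)$ with $I=\bR/\bZ$. The two basic finite element methods
for \eqref{eq:csf} discretize the systems
\begin{equation}\label{eq:systems}
|x_\rho|\,x_t=\Bigl(\frac{x_\rho}{|x_\rho|}\Bigr)_\rho
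\qquad\text{and}\qquad |x_\rho|^2x_t=x_{\rho\rho}.
\end{equation}
The first method is due to Dziuk \cite{Dz91,Dz94}. Fully discrete error bounds
for it are given in \cite{Li,YC}, and for a stabilized variant in \cite{Bai}.
The second was introduced by Deckelnick and Dziuk \cite{DD} and is an instance of
the DeTurck trick \cite{EF}. Deckelnick and N\"urnberg \cite{DN} use it as the
predictor in a second order method, for which they prove an $L^2$--error of order
$O(h^2+(\dt)^2)$; see also \cite{Duan}. Convergence of the scheme of Barrett,
Garcke and N\"urnberg \cite{BGN} for curves has recently been shown in
\cite{YLi,Rao}. All of these results assume a smooth solution, and their
constants depend on its derivatives. They say nothing at or after the first
singular time, although the computations can be carried on. Error bounds past
singularities are known for level set methods, see e.g.\ \cite{De00}. They rest
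on the comparison principle and do not apply to the evolution of immersed curves.

We prove error bounds for the two classical schemes that hold for all times. Let
$x_0:I\to\bR^d$ have Lipschitz constant $\Lambda$, let $S(t)x_0$ be the flow
obtained from ramps, and let $\A(x,y)$ be the least area of a homotopy between
two closed curves. With an absolute constant $c$, for every partition and every
$\dt>0$,
\begin{itemize}\setlength\itemsep{0pt}
\item Dziuk's scheme satisfies
$\sup_{m\geq0}\A(x_h^m,S(t_m)x_0)\leq c\,L(x_0)(\Lambda h+\sqrt{\dt})$,
see Theorem~\ref{thm:dz};
\item the scheme of Deckelnick and Dziuk satisfies the same bound with the
additional factor $\log^3(4+2\Lambda^2/\dt)$, see Theorem~\ref{thm:dd}.
\end{itemize}
For plane Jordan curves, $\A$ dominates the area of the symmetric difference of
the enclosed regions, which is the error measure in experiments such as those of
\cite{JSZ}. We are not aware of an earlier convergence result for either scheme
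beyond a singularity, even without a rate.

The proof does not use Gronwall's lemma. The flow is a contraction for $\A$, so
errors made in different steps are merely added. This follows from the ideas of
\cite{AG,Pe}, and we supply the details in Section~\ref{sec:prelim}. The main
task is to bound the error of a step by the amount of length, or of a related
functional, that the step dissipates, however degenerate the polygon is. In
Section~\ref{sec:crit} we give a criterion for this. Combining an $L^1$--type
contraction with mollification goes back to Kuznetsov's work on conservation laws
\cite{Ku}. Here two more ingredients are needed: a band-limited mollifier, which
controls the total curvature near cusps, and a truncated corrector, which absorbs
consistency errors that are small only in $H^{-1}$. In Sections~\ref{sec:dz} and
\ref{sec:cd} we verify the criterion for the two schemes. Finally, in
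Section~\ref{sec:con} we deduce convergence in length and in the Hausdorff
distance whenever the continued flow is a smooth curve, and we show that the order
$h+\sqrt{\dt}$ cannot be improved.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $\|\cdot\|_p$ for the $L^p$--norm of a periodic function over one
period, and $\|\cdot\|=\|\cdot\|_2$. Unless stated otherwise, $c$ is a positive
absolute constant; in particular it does not depend on $d$. By $a\asymp b$ we
mean $a\leq cb$ and $b\leq ca$.

A curve is a Lipschitz map $x:I\to\bR^d$, and $L(x)=\|x_\rho\|_1$. Circles of
other lengths are identified with $I$ by scaling. We set
\[
\A(x,y)=\inf\Bigl\{\int_0^1\!\!\int_I|H_\rho\wedge H_\lambda|\dd\rho\dd\lambda:
H\text{ Lipschitz},\ H(\cdot,0)=x,\ H(\cdot,1)=y\Bigr\}.
\]
This is a pseudometric, and we write $x\sim y$ if $\A(x,y)=0$. By the area
formula, $x\circ\psi\sim x$ for every Lipschitz map $\psi:I\to I$ of degree one.
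Hence a curve is equivalent to its arclength parameterization. All constant
curves belong to one class $o$. Linear homotopies give
\begin{equation}\label{eq:lin}
\A(x,y)\leq\tfrac12\int_I|x-y|\,(|x_\rho|+|y_\rho|)\dd\rho,\qquad
\A(x,o)\leq L(x)^2,
\end{equation}
while Stokes' theorem shows that, for every smooth one-form $\omega$,
\begin{equation}\label{eq:stokes}
\Bigl|\int_x\omega-\int_y\omega\Bigr|\leq\sup|{\rm d}\omega|\;\A(x,y).
\end{equation}

\subsection{Curve shortening flow through singularities}
A classical solution is a smooth family of immersions that satisfies
\eqref{eq:csf}. We use two standard facts. First, for an immersed initial curve
of class $C^{1,1/2}$, the strictly parabolic second system in \eqref{eq:systems}
has a local solution that is classical for $t>0$ and continuous in $C^1$ at
$t=0$, cf.\ \cite[Chapter~8]{Lu}. Second, the curves of a classical solution are
real analytic in arclength after the initial time, cf.\ \cite[\S2.1]{Pe}.

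We call $t>0$ \emph{regular} for a family of equivalence classes if, on an open
interval containing $t$, the family equals $o$ or is represented by a classical
solution.

\begin{proposition}\label{prop:S}
There are maps $S(t)$, $t\geq0$, on the equivalence classes of curves, with
$S(0)={\rm id}$ and $S(t)o=o$, that have the following properties.
\begin{itemize}\setlength\itemsep{0pt}
\item[(a)] $S(t+t')=S(t)S(t')$ and $\A(S(t)x,S(t)y)\leq\A(x,y)$.
\item[(b)] For smooth $y:I\times[0,T]\to\bR^d$ and $\varepsilon>0$ let
$Y=(y,\varepsilon\rho)$ and
\[
R_\varepsilon(y)=\int_0^T\!\!\int_I
\bigl|Y_\rho\wedge\bigl(Y_t-|Y_\rho|^{-2}Y_{\rho\rho}\bigr)\bigr|\dd\rho\dd t .
\]
Then $\A(S(T)y(\cdot,0),y(\cdot,T))\leq\liminf_{\varepsilon\to0}R_\varepsilon(y)$.
In particular, every classical solution follows $S$.
\item[(c)] The family $t\mapsto S(t)x_0$ is absolutely continuous with respect to
$\A$, and almost every $t>0$ is regular. It is the only family starting from
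$x_0$ with these two properties.
\end{itemize}
\end{proposition}
\begin{proof}
For smooth $x_0$ let $x(\cdot,t)=S^\varepsilon(t)x_0$ solve
$x_t=Q^{-2}x_{\rho\rho}$, where $Q^2=|x_\rho|^2+\varepsilon^2$. Each component of
$w=x_\rho$ satisfies $w_t=(Q^{-2}w_\rho)_\rho$. By the maximum principle
$\|x\|_\infty$ and $\|w\|_\infty$ do not increase, so the equation is uniformly
parabolic. The De Giorgi--Nash and Schauder estimates \cite{LSU} then yield a
global smooth solution, which depends smoothly on parameters. The ramp
$X=(x,\varepsilon\rho)$ solves $X_t=|X_\rho|^{-2}X_{\rho\rho}=\varkappa+b\tau$,
where $\tau$ is its unit tangent and $b$ is a scalar function.

Let $U$ be the derivative of a smooth family of such ramps with respect to a
parameter, with $\varepsilon$ fixed, and let $V$ be the normal part of $U$. If
$\nabla$ denotes the normal part of a derivative, linearization gives
\[
\nabla_tV=\nabla_s^2V+b\nabla_sV+(V\cdot\varkappa)\varkappa,\qquad
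\partial_t({\rm d}s)=(b_s-|\varkappa|^2)\dd s .
\]
Thus $v=(|V|^2+a^2)^{1/2}$, $a>0$, satisfies
$v_t\leq v_{ss}+bv_s+|\varkappa|^2v$, and $\int v\dd s$ does not increase.
Letting $a\to0$, we see that $\int_I|X_\rho\wedge U|\dd\rho$ does not increase.
This is an infinitesimal form of \cite[\S2.4]{Pe}. We apply it to the homotopies
$\lambda\mapsto S^\varepsilon(t)H(\cdot,\lambda)$, with $H$ smooth, and
$\lambda\mapsto S^\varepsilon(T-\lambda)y(\cdot,\lambda)$. In the second case
$U=Y_t-|Y_\rho|^{-2}Y_{\rho\rho}$ at time $\lambda$. As the projection onto
$\bR^d$ does not increase areas,
\begin{align}
\A\bigl(S^\varepsilon(t)H(\cdot,0),S^\varepsilon(t)H(\cdot,1)\bigr)
&\leq\int_0^1\!\!\int_I|H_\rho\wedge H_\lambda|+\varepsilon|H_\lambda|
\dd\rho\dd\lambda,\label{eq:E1}\\
\A\bigl(S^\varepsilon(T)y(\cdot,0),y(\cdot,T)\bigr)&\leq R_\varepsilon(y).
\label{eq:E2}
\end{align}

Now let $x=S^\varepsilon(\cdot)x_0$ with $|x_{0,\rho}|\leq\Lambda$. The Hessian of
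$w\mapsto(|w|^2+\varepsilon^2)^{3/4}$ is at least $\frac34Q^{-1/2}$, so
$\frac{\rm d}{{\rm d}t}\int_IQ^{3/2}\leq-\frac34\int_IQ^{3/2}|x_t|^2$. For
$\varepsilon\leq\varepsilon'\leq2\varepsilon$ the integrand of
$R_{\varepsilon'}(x)$ is at most
$\varepsilon'|x_t|\leq2\varepsilon^{1/4}Q^{3/4}|x_t|$. By \eqref{eq:E2} and a
dyadic summation,
\begin{equation}\label{eq:cauchy}
\A(S^\varepsilon(t)x_0,S^{\varepsilon''}(t)x_0)
\leq c\,t^{1/2}\varepsilon^{1/4}(\Lambda+\varepsilon)^{3/4},
\qquad0<\varepsilon''<\varepsilon .
\end{equation}
In view of \eqref{eq:lin} and the Arzel\`a--Ascoli theorem, the limit
$S(t)x_0=\lim_{\varepsilon\to0}S^\varepsilon(t)x_0$ exists and has a
$\Lambda$--Lipschitz representative bounded by $\|x_0\|_\infty$. When a Lipschitz
homotopy is mollified, its area converges, and its ends change by linear
homotopies of vanishing area. Hence \eqref{eq:E1} gives the contraction property
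for smooth data, and $S(t)$ extends to all curves by mollification. The semigroup
property passes to the limit because \eqref{eq:cauchy} depends on $x_0$ only
through $\Lambda$. Assertion (b) follows from \eqref{eq:E2}.

For (c) we argue as in \cite[\S\S3.3--3.4]{Pe}. Let $X^k$ be ramps with
$\varepsilon_k\to0$ that start from mollifications of $x_0$. Their lengths, and
the integrals $\int_0^\infty\!\int|\varkappa|^2\dd s\dd t$, are at most
$L(x_0)+\varepsilon_k$. The area swept during a set of times of measure $a$ is
therefore at most $(L(x_0)+\varepsilon_k)\sqrt a$, which proves absolute
continuity. By Fatou's lemma, for almost every $t$ there is a subsequence along
which $\int|\varkappa|^2\dd s$ is bounded at time $t$. Parameterizing with
constant speed and passing to the limit, we find that $S(t)x_0$ equals $o$ or is
represented by an immersed $H^2$--curve. In the second case the local solution
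starting from this curve follows $S$, by (a), (b) and continuity. So almost every
$t$ is the left endpoint of an open interval of regular times. At most countably
many such endpoints fail to be regular.

Finally, the distance between two families as in (c) is absolutely continuous. By
(a) and (b) it is nonincreasing near almost every time, and so it vanishes.
\end{proof}

\subsection{Finite elements and finite differences}
Let $0=\rho_0<\dots<\rho_J=1$ be any partition, with $I_j=[\rho_{j-1},\rho_j]$,
$h_j=|I_j|$ and $h=\max_jh_j$. Indices are taken modulo $J$. Let $\Vh$ be the
space of continuous, piecewise affine maps $I\to\bR^d$, let $I_h$ be the nodal
interpolation operator, and let
$(u,v)^h=\frac12\sum_jh_j[(u\cdot v)(\rho_j^-)+(u\cdot v)(\rho_{j-1}^+)]$. We set
$t_m=m\dt$ and $x_h^0=I_hx_0$. Given $x_h^m$, Dziuk's scheme determines
$x_h^{m+1}\in\Vh$ from
\begin{equation}\label{eq:dz}
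\Bigl(\frac{x_h^{m+1}-x_h^m}{\dt},\eta_h|x^m_{h,\rho}|\Bigr)^h
+\bigl(x^{m+1}_{h,\rho},\eta_{h,\rho}|x^m_{h,\rho}|^{-1}\bigr)=0
\qquad\forall\ \eta_h\in\Vh,
\end{equation}
and the scheme of Deckelnick and Dziuk determines it from
\begin{equation}\label{eq:dd}
\Bigl(\frac{x_h^{m+1}-x_h^m}{\dt},\eta_h|x^m_{h,\rho}|^2\Bigr)^h
+\bigl(x^{m+1}_{h,\rho},\eta_{h,\rho}\bigr)=0\qquad\forall\ \eta_h\in\Vh .
\end{equation}
Should an edge have length exactly zero in \eqref{eq:dz}, its endpoints are
treated as one vertex from then on. A constant $x_h^0$ is left unchanged.

By \eqref{eq:lin} and Proposition~\ref{prop:S}(a),
\begin{equation}\label{eq:interp}
\A(S(t)x_h^0,S(t)x_0)\leq L(x_0)\Lambda h .
\end{equation}
It therefore suffices to compare $x_h^m$ with $S(t_m)x_h^0$, and we may assume
that $x_h^0$ is not constant. We write $L_m=L(x_h^m)$, so that $L_0\leq L(x_0)$.
Within one time step, a bar marks quantities on level $m+1$. Thus
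\[
x_j=x_h^m(\rho_j),\quad \bar x_j=x_h^{m+1}(\rho_j),\quad
\xi_j=\bar x_j-x_j,\quad l_j=|x_j-x_{j-1}|,\quad\bar l_j=|\bar x_j-\bar x_{j-1}|.
\]
The unit tangents are $\tau_j$ and $\bar\tau_j$, with the value zero on an edge of
length zero, and $\xi=x_h^{m+1}-x_h^m$. The arclength parameterizations of the two
polygons are $\gamma(s)$ and $\bar\gamma(\sigma)$.

\section{A convergence criterion}\label{sec:crit}

Let $\gamma:\bR/L\bZ\to\bR^d$ and $\bar\gamma:\bR/\bar L\bZ\to\bR^d$ be curves
parameterized by arclength, with $0<\bar L\leq L$, and let
$\bar\tau=\bar\gamma_\sigma$. A \emph{compression} is a nondecreasing
$1$--Lipschitz map $\psi:\bR\to\bR$ with $\psi(s+L)=\psi(s)+\bar L$. We associate
with it
\[
\chi(\sigma)=\max\{s:\psi(s)=\sigma\},\qquad N(\sigma)=\chi(\sigma)-\sigma .
\]
The function $N$ is right-continuous and nondecreasing, with
$N(\sigma+\bar L)=N(\sigma)+L-\bar L$. Conversely, every such $N$ comes from a
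compression. For bounded $L$--periodic Borel functions $v$ and $r\in\bR$ we have
\begin{equation}\label{eq:cov}
\int_0^{\bar L}v\circ\chi\dd\sigma=\int_0^Lv\,\psi'\dd s,\qquad
\int_0^{\bar L}|N(\sigma)-N(\sigma-r)|\dd\sigma=|r|(L-\bar L).
\end{equation}
Throughout this section $\delta\geq\sqrt{\dt}$ and $K\geq1$ are fixed, and $c$ may
depend on $K$.

\begin{definition}\label{def:adm}
The step from $\gamma$ to $\bar\gamma$ is \emph{admissible with defect}
$\beta\geq0$ if there are a compression $\psi$ and a measurable field
$F:\bR/\bar L\bZ\to\bR^d$ such that
\begin{subequations}
\begin{gather}
|\bar\gamma\circ\psi-\gamma|\leq K\delta,\qquad|F|\leq K,\label{eq:A1}\\
f=\bar\gamma-\gamma\circ\chi-\dt\,F_\sigma\ \text{ is a measure of total
variation at most }\delta\beta,\label{eq:A2}\\
\dt\,\|F-\bar\tau\|^2+\dt\sup_{|r|\leq\delta}\|\bar\tau(\cdot+r)-\bar\tau\|^2
\leq\delta^2\beta.\label{eq:A3}
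\end{gather}
\end{subequations}
\end{definition}

\begin{theorem}\label{thm:crit}
Let $\gamma^0,\dots,\gamma^M$ have lengths $L_0,\dots,L_M$, and suppose that the
step from $\gamma^m$ to $\gamma^{m+1}$ is admissible with defect $\beta_m$ for
each $m<M$. Then
\[
\A(\gamma^M,S(t_M)\gamma^0)\leq c\,\delta\Bigl(L_0+\sum_{m=0}^{M-1}\beta_m\Bigr).
\]
\end{theorem}
\begin{proof}
We call a periodic function band-limited if it is a trigonometric polynomial that
contains only terms $e^{ik\sigma}$ with $|k|\leq1/\delta$. We first compare $S$
with the linear heat flow of such a function, which need not be an immersion.

\begin{lemma}\label{lem:heat}
Let $X$ be a band-limited solution of $X_t=X_{\sigma\sigma}$ on
$\bR/\bar L\bZ\times[0,\dt]$ with $|X_\sigma|\leq c$. Then
\[
\A\bigl(S(\dt)X(0),X(\dt)\bigr)\leq\frac c\delta\int_0^{\dt}
\bigl\|1-|X_\sigma|\bigr\|^2+\delta^2\|X_{\sigma\sigma}\|^2\dd t .
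\]
\end{lemma}
\begin{proof}
Fix $t$ and let $W=(X_\sigma,\varepsilon)$ with $0<\varepsilon\leq1$. The
integrand of $R_\varepsilon(X)$ is $|1-|W|^{-2}|\,|W\wedge W_\sigma|$. Where
$|W|\geq\frac14$, it is at most $5|1-|W||\,|W_\sigma|$, and Young's inequality
applies. Elsewhere it is at most $|(W/|W|)_\sigma|$. By
Proposition~\ref{prop:S}(b) it suffices to show that
\begin{equation}\label{eq:tc}
\int_{\{|W|<1/4\}}|(W/|W|)_\sigma|\dd\sigma
\leq\frac c\delta\,\bigl|\{|W|<\tfrac12\}\bigr|,
\end{equation}
since the right hand side is at most $c\delta^{-1}\|1-|W|\|^2$.

Let $\zeta$ be a standard Gaussian vector in $\bR^{d+1}$. By Crofton's formula on
the sphere, cf.\ \cite{Mi}, the integral of $|(W/|W|)_\sigma|$ over an interval is
$\pi$ times the expected number of zeros of $\zeta\cdot W$ in that interval. If
$|W|<\frac12$ everywhere, then \eqref{eq:tc} holds because $\zeta\cdot W$ almost
surely has at most $\bar L/(\pi\delta)$ zeros.

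Otherwise let $(\sigma_0,\sigma_0+r)$ be a component of $\{|W|<\frac12\}$ that
meets $\{|W|<\frac14\}$. Bernstein's inequalities give $|W_\sigma|\leq c/\delta$
and $|W(z)|\leq c\,e^{|{\rm Im}\,z|/\delta}$ for $z\in\mathbb C$. In particular
$\delta\leq cr$. Moreover,
\[
\mathbb E\log|\zeta\cdot W(z)|\leq\log|W(z)|,\qquad
\mathbb E\log|\zeta\cdot W(\sigma_0)|=\log\tfrac12+\mathbb E\log|\zeta_1|\geq-c .
\]
Jensen's formula on the disc $|z-\sigma_0|\leq2r$ now bounds the expected number
of zeros in the component by $c(1+r/\delta)\leq cr/\delta$. Summation over the
components yields \eqref{eq:tc}.
\end{proof}

Fix an even Schwartz function $\varphi\geq0$ with integral one whose Fourier
transform is supported in $[-1,1]$. Let $G$ denote convolution over $\bR$ with
$\varphi_\delta=\delta^{-1}\varphi(\cdot/\delta)$. For $v$ of any period, $Gv$ is
band-limited and $\|\partial^kGv\|_p\leq c_k\delta^{-k}\|v\|_p$. Starting from
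$u^0=0$, we shall construct continuous correctors $u^m:\bR/L_m\bZ\to\bR^d$ with
$|u^m|\leq\delta$, and we set
\[
X^m=G^2\gamma^m+Gu^m .
\]
Then $|X^m-\gamma^m|\leq c\delta$ and $|X^m_s|\leq c$, so that
$\A(X^m,\gamma^m)\leq c\delta L_0$.

Consider one step, and write $\gamma,\bar\gamma,L,\bar L,u,\beta$ for
$\gamma^m,\gamma^{m+1},L_m,L_{m+1},u^m,\beta_m$. Put $b^2=\delta^2\beta/\dt$. By
\eqref{eq:A3}, $\|\bar\tau(\cdot+r)-\bar\tau\|\leq(1+|r|/\delta)b$ for all $r$.
As the derivatives of $\varphi$ have integral zero, it follows that
\begin{equation}\label{eq:moll}
\|G\bar\tau-\bar\tau\|+\delta^k\|\partial^kG\bar\tau\|
+\delta^k\|\partial^kGF\|\leq cb,\qquad k=1,2,3 .
\end{equation}
Let $z$ solve, on $\bR/\bar L\bZ\times(0,\dt]$,
\[
z_t-z_{\sigma\sigma}=-g_\sigma,\quad z(0)=u\circ\chi,\qquad\text{where}\quad
g=G(F-\bar\tau)+(\dt-t)\,GF_{\sigma\sigma}.
\]
We have $\|g\|\leq cb$ and $|g_\sigma|\leq c/\delta$, so $|z|\leq c\delta$ by the
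maximum principle. Define $u^{m+1}$ as the pointwise projection of $z(\dt)$ onto
the closed ball of radius $\delta$ about the origin. Then
$|z(\dt)|^2-|u^{m+1}|^2\geq2\delta|z(\dt)-u^{m+1}|$. We test the equation with
$z$ and note that $\|u\circ\chi\|\leq\|u\|$ by \eqref{eq:cov}. This gives
\begin{equation}\label{eq:energy}
\int_0^{\dt}\|z_\sigma\|^2\dd t+2\delta\|z(\dt)-u^{m+1}\|_1
\leq\|u^m\|^2-\|u^{m+1}\|^2+c\delta^2\beta .
\end{equation}

The choice of $g$ ensures that the band-limited function
\[
X(t)=G^2\bar\gamma-(\dt-t)\,G^2F_\sigma+Gz(t)
\]
solves $X_t=X_{\sigma\sigma}$. It satisfies $|X-\bar\gamma|\leq c\delta$ and
$|X_\sigma|\leq c$. By \eqref{eq:moll},
$\|X_\sigma-\bar\tau\|+\delta\|X_{\sigma\sigma}\|\leq c(b+\|z_\sigma\|)$. Hence
Lemma~\ref{lem:heat} and \eqref{eq:lin} imply
\begin{equation}\label{eq:step1}
\A\bigl(S(\dt)X(0),X^{m+1}\bigr)\leq c\delta\beta
+\frac c\delta\int_0^{\dt}\|z_\sigma\|^2\dd t+c\|z(\dt)-u^{m+1}\|_1 .
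\end{equation}

It remains to compare $X^m$ with $X(0)=G^2(\gamma\circ\chi)+G^2f+G(u\circ\chi)$.
Abbreviate $a(\sigma,r)=N(\sigma)-N(\sigma-r)$. Since $\gamma$ is $1$--Lipschitz,
\[
|G^2(\gamma\circ\chi)-(G^2\gamma)\circ\chi|(\sigma)
\leq\int_\bR(\varphi_\delta*\varphi_\delta)(r)\,|a(\sigma,r)|\dd r .
\]
Next, $G(u\circ\chi)(\sigma)$ and $(Gu)(\chi(\sigma))$ are the averages of $u$ with
respect to the probability densities $p_1(s)=\varphi_\delta(\sigma-\psi(s))\psi'(s)$
and $p_2(s)=\varphi_\delta(\chi(\sigma)-s)$. They differ by at most
$2\delta\int(p_1-p_2)_+\leq2\delta\int(p_1-\psi'p_2)_+$. Substituting
$s=\chi(\sigma-r)$ we obtain
\begin{align*}
|G(u\circ\chi)-(Gu)\circ\chi|(\sigma)
&\leq2\delta\int_\bR\bigl(\varphi_\delta(r)-\varphi_\delta(r+a(\sigma,r))\bigr)_+\dd r\\
&\leq2\int_\bR\varphi^\sharp_\delta(r)\,|a(\sigma,r)|\dd r,
\end{align*}
where $\varphi^\sharp(r)=\varphi(r)+\sup_{|r'-r|\leq1}|\varphi'(r')|$. Together
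with \eqref{eq:cov} and \eqref{eq:A2}, these bounds yield
$\|X^m\circ\chi-X(0)\|_1\leq c\delta(\beta+L-\bar L)$. In addition,
$|X^m-X(0)\circ\psi|\leq c\delta$ by \eqref{eq:A1}. Writing $1=\psi'+(1-\psi')$ and
using \eqref{eq:lin}, we conclude that
\begin{equation}\label{eq:step2}
\A(X^m,X(0))\leq c\int_0^L|X^m-X(0)\circ\psi|\dd s\leq c\delta(\beta+L-\bar L).
\end{equation}

Let $E^m=\A(X^m,S(t_m)X^0)$. By Proposition~\ref{prop:S}(a) and
\eqref{eq:energy}--\eqref{eq:step2}, there is $c_1=c_1(K)$ such that
\[
E^{m+1}+\frac{c_1}\delta\|u^{m+1}\|^2\leq E^m+\frac{c_1}\delta\|u^m\|^2
+c\delta(\beta_m+L_m-L_{m+1}).
\]
We sum over $m$, and then replace $X^0$ and $X^M$ by $\gamma^0$ and $\gamma^M$ at
the cost $c\delta L_0$.
\end{proof}

\section{An error bound for Dziuk's scheme}\label{sec:dz}

In nodal form, \eqref{eq:dz} reads
\begin{equation}\label{eq:dzn}
\mu_j\xi_j=\dt\,(p_{j+1}-p_j),\qquad\text{where}\quad
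\mu_j=\tfrac12(l_j+l_{j+1}),\quad p_j=\frac{\bar x_j-\bar x_{j-1}}{l_j}.
\end{equation}
Note that $\xi_j-\xi_{j-1}=l_j(p_j-\tau_j)$ and $\bar l_j=|p_j|\,l_j$. We begin with
the elementary stability properties.

\begin{lemma}\label{lem:dz}
The scheme \eqref{eq:dz} has a unique solution, which is not constant. It
satisfies $|p_j|\leq1$ for all $j$, and
\begin{equation}\label{eq:dzstab}
\frac1{\dt}\sum_j\mu_j|\xi_j|^2\leq\sum_jl_j(1-|p_j|)=L_m-L_{m+1}.
\end{equation}
\end{lemma}
\begin{proof}
The system matrix is positive definite. If $p=0$, then $\xi=0$, and $x_h^m$ would
be constant. From \eqref{eq:dzn} we have
\[
l_j(p_j-\tau_j)=\dt\Bigl(\frac{p_{j+1}-p_j}{\mu_j}+\frac{p_{j-1}-p_j}{\mu_{j-1}}\Bigr).
\]
At an index where $|p_j|$ is maximal this gives $p_j\cdot(p_j-\tau_j)\leq0$, whence
$|p_j|\leq1$. Multiplying \eqref{eq:dzn} by $\xi_j/\dt$ and summing by parts, we
see that the left hand side of \eqref{eq:dzstab} equals
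$\sum_jl_j\,p_j\cdot(\tau_j-p_j)\leq\sum_jl_j|p_j|(1-|p_j|)$.
\end{proof}

We can now prove the first of our two main results.

\begin{theorem}\label{thm:dz}
Let $x_0:I\to\bR^d$ have Lipschitz constant $\Lambda$. For every partition and
every $\dt>0$, the solution of \eqref{eq:dz} satisfies
\[
\sup_{m\geq0}\A\bigl(x_h^m,S(t_m)x_0\bigr)\leq c\,L(x_0)\bigl(\Lambda h+\sqrt{\dt}\bigr).
\]
\end{theorem}
\begin{proof}
Let $\delta=\Lambda h+\sqrt{\dt}$. Edges never grow, so $l_j\leq\delta$. We show
that each step is admissible with an absolute constant $K$ and with defect $cD$,
where $D=L_m-L_{m+1}$. These defects sum to at most $cL_0$, so the assertion will
follow from Theorem~\ref{thm:crit} and \eqref{eq:interp}.

We regard $\xi$, $p$ and $\tau$ as functions of the old arclength $s$, with nodes
$s_j$. On $[s_{j-1},s_j]$ define
\[
\widehat F(s)=p_j-\frac{l_j\xi_{j-1}}{2\dt}+\frac1{\dt}\int_{s_{j-1}}^s\xi .
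\]
The value at the right endpoint is $p_j+l_j\xi_j/(2\dt)$. So \eqref{eq:dzn} says
precisely that $\widehat F$ is continuous, and hence $\dt\,\widehat F_s=\xi$. On the
$j$-th edge, $|\widehat F-p_j|\leq l_j(|\xi_{j-1}|+|\xi_j|)/\dt\leq8$ by
\eqref{eq:dzn} and $|p|\leq1$. Together with \eqref{eq:dzstab} this gives
\begin{equation}\label{eq:Fhat}
|\widehat F|\leq9,\qquad\dt\,\|\widehat F-p\|^2\leq4\delta^2D,\qquad
\dt\,\|\widehat F_s\|^2\leq D .
\end{equation}
As $|\widehat F_{ss}|=|p-\tau|/\dt\leq2/\dt$, a Taylor expansion with increment
$\sqrt{\dt}$ shows that $|\xi|=\dt|\widehat F_s|\leq19\sqrt{\dt}$.

Let $\psi(s)=\int_0^s|p|$ and $F=\widehat F\circ\chi$. Then $\psi$ is a compression
with $\bar\gamma\circ\psi=\gamma+\xi$, and \eqref{eq:A1} holds. Moreover,
$\bar\gamma-\gamma\circ\chi=\xi\circ\chi$. For a smooth periodic test function
$\eta$, \eqref{eq:cov} and an integration by parts give
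\[
\langle f,\eta\rangle=\int_0^{L_m}\xi\cdot(\eta\circ\psi)\,\psi'
+\dt\,\widehat F\cdot(\eta\circ\psi)_s\dd s
=-\int_0^{L_m}(1-\psi')\,\xi\cdot(\eta\circ\psi)\dd s .
\]
So the total variation of $f$ is at most $19\delta D$, which is \eqref{eq:A2}.

On every edge that does not collapse we have $|p_j-\bar\tau_j|=1-|p_j|$. Therefore
\[
\dt\,\|F-\bar\tau\|^2\leq2\dt\,\|\widehat F-p\|^2+2\dt\,D\leq10\,\delta^2D .
\]
It remains to estimate translates, and we may do so for $F$ in place of
$\bar\tau$. By \eqref{eq:cov}, the set of $\sigma$ with
$\chi(\sigma+\delta)-\chi(\sigma)>2\delta$ has measure at most $D$. For all other
$\sigma$ and $0\leq r\leq\delta$,
\[
|F(\sigma+r)-F(\sigma)|^2\leq2\delta\int_{\chi(\sigma)}^{\chi(\sigma+\delta)}
|\widehat F_s|^2\dd s .
\]
Fubini's theorem and \eqref{eq:Fhat} now yield
$\dt\,\|F(\cdot+r)-F\|^2\leq c\dt\,D+2\delta^2\dt\,\|\widehat F_s\|^2\leq c\delta^2D$.
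This proves \eqref{eq:A3}.
\end{proof}

\section{An error bound for the scheme of Deckelnick and Dziuk}\label{sec:cd}

The tangential motion in \eqref{eq:dd} allows edges to grow, and it is not
controlled by the loss of length. We use a second Lyapunov functional to control
it. Let $w_j=(x_j-x_{j-1})/h_j$ and $q_j=|w_j|$. Then \eqref{eq:dd} reads
\begin{equation}\label{eq:ddn}
\mu_j\xi_j=\dt\,(\bar w_{j+1}-\bar w_j),\qquad\text{where now}\quad
\mu_j=\tfrac12(h_jq_j^2+h_{j+1}q_{j+1}^2).
\end{equation}
In this section we set
\[
\Theta=\log(4+2\Lambda^2/\dt),\qquad\delta=\Theta\,(\Lambda h+\sqrt{\dt}),\qquad
\theta=\dt/\delta .
\]
We attach to the $j$-th edge and to the $j$-th node the quantities
\[
a_j=\frac{h_j|\bar w_j-w_j|^2}{q_j+\bar q_j+\theta},\qquad
b_j=\frac{|\xi_j|\,|\bar w_{j+1}-\bar w_j|}{\bar q_j+\bar q_{j+1}+\theta},
\qquad\text{and let}\quad D^m=\sum_j(a_j+b_j).
\]

\begin{lemma}\label{lem:dd}
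The scheme \eqref{eq:dd} has a unique solution, which is not constant. It
satisfies $q_j\leq\Lambda$, $L_{m+1}\leq L_m$ and $|\xi_j|\leq\delta$. If
$\delta\leq\Lambda$, then $\sum_{m\geq0}D^m\leq2\Theta L_0$.
\end{lemma}
\begin{proof}
Since $\mu\not\equiv0$, the form
$\mathcal B(y,z)=\sum_j\mu_jy_jz_j+\dt\,(y_\rho,z_\rho)$ is positive definite. If
$\bar w=0$, then $\xi$ vanishes at both ends of an edge with $q_j>0$, which is
absurd. For a convex function $\Phi$ on $\bR^d$ and a selection $\Phi'$ of its
subdifferential, summation by parts gives
\begin{align}
\sum_jh_j\bigl(\Phi(w_j)-\Phi(\bar w_j)\bigr)
={}&\sum_jh_j\bigl(\Phi(w_j)-\Phi(\bar w_j)-\Phi'(\bar w_j)\cdot(w_j-\bar w_j)\bigr)
\nonumber\\
&+\sum_j\xi_j\cdot\bigl(\Phi'(\bar w_{j+1})-\Phi'(\bar w_j)\bigr).\label{eq:entropy}
\end{align}
By \eqref{eq:ddn}, either $\bar w_{j+1}=\bar w_j$ or $\xi_j$ is a positive multiple
of $\bar w_{j+1}-\bar w_j$. So every term on the right is nonnegative. The choices
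$\Phi=(|w|-\Lambda)_+$ and $\Phi=|w|$ give the first two bounds. Next, take
$\Phi(w)=\int_0^{|w|}\log(1+r/\theta)\dd r$. Its Hessian is at least
$(|w|+\theta)^{-1}$, so the right hand side of \eqref{eq:entropy} is at least
$\frac12D^m$. If $\delta\leq\Lambda$, then $0\leq\Phi(w)\leq\Theta|w|$ for
$|w|\leq\Lambda$, and the last bound follows.

To estimate $\xi_i$ we use exponential weights as in \cite{Da}. Define the discrete
Green's function $g$ by $\mathcal B(g,z)=z_i$ for all $z$. The discrete maximum
principle gives $g\geq0$, and we have
\[
\sum_j\mu_jg_j=1,\qquad\bar x_i=\sum_j\mu_jg_jx_j .
\]
Let $\mu_*=\sum_j\mu_j\leq\Lambda^2$. Since $\dt\,\|g_\rho\|^2\leq g_i$, we have
$g_i\leq\min g+\|g_\rho\|\leq\mu_*^{-1}+(g_i/\dt)^{1/2}$. Hence
$g_i\leq2\mu_*^{-1}+(\dt)^{-1}$.

Let $r_j$ be the distance from $x_i$ to $x_j$ along the polygon, let
$\delta_0=\delta/\Theta$, and put $\omega_j=\exp(r_j/(2\delta_0))$. As
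$l_j\leq\delta_0$, we have
$(\omega_j-\omega_{j-1})^2\leq\omega_j\omega_{j-1}l_j^2/(2\delta_0^2)$. Moreover,
\[
(g_j-g_{j-1})(\omega_j^2g_j-\omega_{j-1}^2g_{j-1})
=(\omega_jg_j-\omega_{j-1}g_{j-1})^2-g_jg_{j-1}(\omega_j-\omega_{j-1})^2 .
\]
Since $l_j^2/h_j=h_jq_j^2$ and $\dt\leq\delta_0^2$, the choice $z=\omega^2g$ yields
$\sum_j\mu_j\omega_j^2g_j^2\leq2g_i$. Thus
$\sum_j\mu_jg_j\omega_j\leq(2\mu_*g_i)^{1/2}\leq e^{\Theta/2}$, and Jensen's
inequality gives $|\xi_i|\leq\sum_j\mu_jg_jr_j\leq\delta_0\Theta=\delta$.
\end{proof}

Our second main result is the following.

\begin{theorem}\label{thm:dd}
Let $x_0:I\to\bR^d$ have Lipschitz constant $\Lambda$. For every partition and
every $\dt>0$, the solution of \eqref{eq:dd} satisfies
\[
\sup_{m\geq0}\A\bigl(x_h^m,S(t_m)x_0\bigr)
\leq c\,L(x_0)\bigl(\Lambda h+\sqrt{\dt}\bigr)\log^3\Bigl(4+\frac{2\Lambda^2}{\dt}\Bigr).
\]
\end{theorem}
\begin{proof}
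We first consider a step with $L_{m+1}\geq20\delta$, so that in particular
$\delta\leq\Lambda$. All edges have length at most $\delta$. We can therefore group
them into arcs $B$ of consecutive edges whose lengths on level $m+1$ lie in
$[\delta,3\delta]$. Let $B^*$ consist of $B$ and its two neighbours on either side.
Arcs are sets of indices, so they make sense on every time level. Let $D^k(B^*)$ be
the part of $D^k$ that belongs to the edges and the interior nodes of $B^*$. With
$n=\lceil\Theta\rceil$ and a small absolute constant $\varepsilon_0$, we call $B$
\emph{good} if
\[
m\geq n\qquad\text{and}\qquad\sum_{k=m-n}^mD^k(B^*)\leq\varepsilon_0\theta,
\]
and \emph{bad} otherwise. Let $Z_m$ be the number of bad arcs. Note that
$(n+1)\theta\leq3\delta$, and that each index lies in at most five of the sets
$B^*$. Summing over the steps under consideration, Lemma~\ref{lem:dd} gives
\begin{equation}\label{eq:count}
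\theta\sum_mZ_m\leq\frac{n\theta L_0}\delta+\frac{5(n+1)}{\varepsilon_0}\sum_kD^k
\leq c\,\Theta^2L_0 .
\end{equation}
The next lemma shows that the tangential motion has evened out the mesh on good
arcs.

\begin{lemma}\label{lem:good}
Let $B$ be good and $D=D^m(B^*)$. Then both components of $B^*\setminus B$ have
length at least $\delta$ on level $m$. There is $M\geq\theta$ such that
$q_j\asymp\bar q_j\asymp M$ on $B^*$ and, summing over the interior nodes of $B^*$,
\[
\sum|w_{j+1}-w_j|\leq cM,\qquad
\sum|\bar w_{j+1}-\bar w_j|\leq cM(D/\theta)^{1/2}\leq cM .
\]
\end{lemma}
\begin{proof}
Let $\lambda_k$ be the length on level $k$ of any set of edges of $B^*$. By the
definition of $a_j$,
$|\lambda_{k+1}-\lambda_k|^2\leq D^k(B^*)(\lambda_k+\lambda_{k+1}+\theta)$. Hence
\[
\sum_{k=m-n}^m\bigl|\sqrt{\lambda_{k+1}+\delta}-\sqrt{\lambda_k+\delta}\bigr|
\leq\sum_{k=m-n}^mD^k(B^*)^{1/2}\leq(3\varepsilon_0\delta)^{1/2}.
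\]
For small $\varepsilon_0$ we infer that $|\lambda_k-\lambda_{m+1}|\leq\delta$ for
$m-n\leq k\leq m$. This proves the first claim.

From now on $\lambda_k$ is the length of $B^*$ itself, so that
$4\delta\leq\lambda_k\leq16\delta$. Let $M_k$ be the maximum of $|w|$ and $V_k$ the
total variation of $w$ on $B^*$, both on level $k$. Let $|B^*|\leq1$ be the sum of
the $h_j$ over $B^*$. Then $\theta\leq4\delta\leq\lambda_k\leq M_k\leq\Lambda$. In
the step from $k$ to $k+1$, \eqref{eq:ddn} gives
$|\bar w_{j+1}-\bar w_j|^2\leq3M_{k+1}\mu_jb_j/\dt$ at the interior nodes, while
$\sum\mu_j\leq M_k\lambda_k$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:V}
V_{k+1}^2\leq48\,M_kM_{k+1}D^k(B^*)/\theta\leq48\,\varepsilon_0M_kM_{k+1}.
\end{equation}
Call level $k$ uniform if $V_k\leq\frac12M_k$. If $M_k\leq8M_{k+1}$, then level
$k+1$ is uniform by \eqref{eq:V}, for small $\varepsilon_0$. If level $k$ is
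uniform, then
\[
\tfrac12M_k|B^*|\leq\lambda_k\leq4\lambda_{k'}\leq4M_{k'}|B^*|
\]
for every level $k'$ in our range, so that $M_k\leq8M_{k'}$. Thus uniformity
propagates forward in time. Since $\Lambda/(4\delta)\leq e^{\Theta/2}<8^n$, there is
a $k\in\{m-n,\dots,m-1\}$ with $M_k\leq8M_{k+1}$. So the levels $m$ and $m+1$ are
uniform, and $M_m\asymp M_{m+1}$. The lemma follows with $M=M_{m+1}$ from
\eqref{eq:V}.
\end{proof}

\begin{lemma}\label{lem:adm}
The step is admissible with an absolute constant $K$ and with defect
$c(D^m+\theta Z_m)$.
\end{lemma}
\begin{proof}
\emph{The compression.} Let $s(\rho)$ and $\sigma(\rho)$, $\rho\in\bR$, be the
arclength functions of the old and the new polygon. The function
$s+\bar\tau\cdot\xi-\sigma$ has the derivative $q_j-\bar\tau_j\cdot w_j\geq0$ in
$I_j$ and the jump $\xi_j\cdot(\bar\tau_{j+1}-\bar\tau_j)\geq0$ at $\rho_j$. Hence
\[
\chi(\sigma(\rho))=s(\rho)+\bar\tau(\rho)\cdot\xi(\rho),
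\]
extended to the vertices by right-continuity, defines a compression $\psi$. Given
$s_0\in\bR$, let $[\rho_-,\rho_+]$ be the set on which $\sigma(\rho)=\psi(s_0)$. The
point $s_0$ lies between the one-sided limits of $\chi$ at $\psi(s_0)$, and these
are within $\delta$ of $s(\rho_\pm)$. So $|s_0-s(\rho)|\leq\delta$ for some
$\rho\in[\rho_-,\rho_+]$, and
$|\bar\gamma(\psi(s_0))-\gamma(s_0)|\leq|\xi(\rho)|+\delta\leq2\delta$. At
$\sigma=\sigma(\rho)$ we have
\begin{equation}\label{eq:v}
v:=\bar\gamma-\gamma\circ\chi=\xi-\int_0^{\bar\tau\cdot\xi}\tau(s(\rho)+r)\dd r,
\qquad|v|\leq2|\xi| .
\end{equation}

\emph{The field $F$.} We set $F=0$ on bad arcs. Let
$P_j={\rm Id}-\bar\tau_j\otimes\bar\tau_j$. On an edge $[\sigma_{j-1},\sigma_j]$ of a
good arc we put
\[
F(\sigma)=\bar\tau_j-\frac{\bar l_jP_j\xi_{j-1}}{2\dt}
+\frac1{\dt}\int_{\sigma_{j-1}}^\sigma P_j\xi .
\]
Then $f$ has the density $v-P\xi$ on good arcs and the density $v$ on bad arcs. It
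has the atoms $-\dt\,[F]_j$ at the nodes, where $[F]_j$ denotes the jump of $F$.

\emph{Good arcs.} Let $B$ be good, let $D$ and $M$ be as in Lemma~\ref{lem:good},
and let $\hat l_j=\bar l_j+\bar l_{j+1}$. On $B^*$ we have $\mu_j\asymp M\hat l_j$,
and so
\begin{equation}\label{eq:equiv}
a_j\asymp\frac{\bar l_j|\bar w_j-w_j|^2}{M^2},\qquad
b_j\asymp\frac{\hat l_j|\xi_j|^2}{\dt},\qquad
\nu_j:=\frac{|\bar w_{j+1}-\bar w_j|}M\asymp\frac{\hat l_j|\xi_j|}{\dt},
\qquad\nu_j\leq c .
\end{equation}
Since $|F-\bar\tau_j|\leq\bar l_j(|\xi_{j-1}|+|\xi_j|)/\dt$, we obtain $|F|\leq c$.
This completes \eqref{eq:A1}. By Lemma~\ref{lem:good}, the variation of $\tau$ on
$B^*$ is at most $c$, and that of $\bar\tau$ is at most $c(D/\theta)^{1/2}$. It
follows that
\begin{equation}\label{eq:goodA3}
\dt\int_B|F-\bar\tau|^2+|\bar\tau(\cdot+r)-\bar\tau|^2\dd\sigma\leq c\delta^2D,
\qquad|r|\leq\delta .
\end{equation}
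Next, \eqref{eq:equiv} gives $\int_B|\xi|^2\dd\sigma\leq c\dt\,D$ and
$\int_B|\xi_\sigma|^2+|\bar\tau-\tau|^2\dd\sigma\leq cD$. Hence
$R=\max_B|\xi|\leq\delta$ satisfies
$R^2\leq c(\dt/\delta+\sqrt{\dt})D\leq c\delta D$. By \eqref{eq:v},
\[
|v-P\xi|\leq|\xi|\,|\bar\tau-\tau|+\int_{-R}^R|\tau(s+r)-\tau(s)|\dd r,
\]
and the points $s+r$ stay in $B^*$. As ${\rm d}\sigma\asymp{\rm d}s$ there, we get
\[
\int_B|v-P\xi|\dd\sigma\leq c\sqrt{\dt}\,D+cR^2\leq c\delta D .
\]
At a node between two edges of good arcs,
\[
\dt\,[F]_j=\dt\,(\bar\tau_{j+1}-\bar\tau_j)
-\tfrac12(\bar l_jP_j+\bar l_{j+1}P_{j+1})\xi_j .
\]
A Taylor expansion and \eqref{eq:ddn} show that
$\dt\,(\bar\tau_{j+1}-\bar\tau_j)=\mu_j\bar q_j^{-1}P_j\xi_j+O(\dt\,\nu_j^2)$.
Furthermore, $|P_{j+1}-P_j|\leq c\nu_j$ and
\[
\bigl|\mu_j\bar q_j^{-1}-\tfrac12\hat l_j\bigr|
\leq c\sum_{i=j}^{j+1}h_i|\bar w_i-w_i|+c\,\hat l_j\nu_j .
\]
Using \eqref{eq:equiv} once more, we arrive at
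\[
\dt\,|[F]_j|\leq c\bigl(\dt\,(a_j+a_{j+1})\,b_j\bigr)^{1/2}+c\,\hat l_jb_j
\leq c\delta(a_j+a_{j+1}+b_j).
\]
Altogether, the good arcs contribute at most $c\delta D^m$ to \eqref{eq:A2} and at
most $c\delta^2D^m$ to \eqref{eq:A3}.

\emph{Bad arcs.} Each bad arc contributes at most $c\dt\,\delta=c\delta^2\theta$ to
\eqref{eq:A3}. The atoms of $f$ at its ends are at most $c\dt=c\delta\theta$. It
remains to bound $\int|v|\dd\sigma\leq\sum\bar l_j(|\xi_{j-1}|+|\xi_j|)$, taken over
the bad arcs, and we may assume that $Z_m\geq1$. The edges with $\bar q_j<\theta$
have total length at most $\theta$, so they contribute at most $2\delta\theta$. For
the other edges and $i\in\{j-1,j\}$ we claim that
\begin{equation}\label{eq:badedge}
\bar l_j|\xi_i|\leq c\delta(a_j+b_i)+\theta\,\bar l_j .
\end{equation}
If $q_j<\frac12\bar q_j$, then $a_j\geq\bar l_j/10$, and we use $|\xi_i|\leq\delta$.
Otherwise let $y=\bar l_j|\xi_i|/\dt$. By \eqref{eq:ddn},
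$|\bar w_{i+1}-\bar w_i|\geq\bar q_jy/8$. The denominator of $b_i$ is at most
$3\bar q_j+|\bar w_{i+1}-\bar w_i|$, and so $b_i\geq|\xi_i|\,y/(24+y)$. For $y\geq1$
this gives $\bar l_j|\xi_i|\leq25\delta b_i$. For $y<1$ it gives
$\bar l_j|\xi_i|^2/\dt\leq25b_i$, and we use
$|\xi_i|\leq\delta|\xi_i|^2/\dt+\theta$. This proves \eqref{eq:badedge}. By
summation, the bad arcs contribute at most $c\delta(D^m+\theta Z_m)$ to
\eqref{eq:A2}.
\end{proof}

We now finish the proof of Theorem~\ref{thm:dd}. Theorem~\ref{thm:crit},
Lemmas~\ref{lem:dd} and \ref{lem:adm}, and \eqref{eq:count} show that
\begin{equation}\label{eq:final}
\A(x_h^m,S(t_m)x_h^0)\leq c\,\delta\,\Theta^2L_0
\end{equation}
as long as $L_m\geq20\delta$. Suppose that $k$ is the first index with
$L_k<20\delta$. By \eqref{eq:lin}, $\A(x_h^m,o)\leq20\delta L_0$ for all $m\geq k$.
If $k\geq1$, then also $\A(x_h^{k-1},o)\leq21\delta L_0$, because
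$|\xi|\leq\delta$. The function $t\mapsto\A(S(t)x_h^0,o)$ is nonincreasing, and by
what we have shown it is at most $c\delta\Theta^2L_0$ at $t=t_{\max(k-1,0)}$. So
\eqref{eq:final} holds for all $m$, and the theorem follows from \eqref{eq:interp}.
\end{proof}

\section{Convergence of the curves and optimality}\label{sec:con}

\subsection{Length and Hausdorff distance}
The pseudometric $\A$ does not see an arc that is traversed back and forth. The
next result shows that no such arcs survive in the limit at regular times before
extinction, however many singularities have occurred earlier.

\begin{corollary}\label{cor:haus}
Suppose that $S(\cdot)x_0$ is represented near $t>0$ by a classical solution $y$.
Consider solutions of \eqref{eq:dz} or \eqref{eq:dd} with $h,\dt\to0$ and
$t_m\to t$. In the case of \eqref{eq:dd}, assume also that $h|\log\dt|^3\to0$. Then
$L(x_h^m)\to L(y(\cdot,t))$, and $x_h^m(I)\to y(I,t)$ in the Hausdorff distance.
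\end{corollary}
\begin{proof}
Let $[x]$ be the current $\omega\mapsto\int_x\omega$. By \eqref{eq:stokes} it
depends only on the class of $x$. If a closed analytic curve $\gamma$ of unit speed
passes through infinitely many points in both directions, then
$\gamma(s)=\gamma(s_0-s)$ identically for some $s_0$. This contradicts
$\gamma_s(s_0/2)\neq0$. So there is no cancellation in the current of a curve of a
classical solution: its mass is the length, and its support is the trace.

By Theorems~\ref{thm:dz} and \ref{thm:dd}, $[x_h^m]\to[y(\cdot,t)]\neq0$. Hence the
$\Lambda$--Lipschitz curves $x_h^m$ stay in a bounded set. Each uniform limit $x$ of
a subsequence satisfies $[x]=[y(\cdot,t)]$ and, along that subsequence,
\begin{equation}\label{eq:lsc}
0<L(y(\cdot,t))\leq L(x)\leq\liminf L_m .
\end{equation}

Fix a small $a>0$. We claim that, for fine discretizations, there is a step that
ends at a time $t_k\in[t-2a,t-a]$ and satisfies
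\begin{equation}\label{eq:flat}
\sup_{|r|\leq\delta}\|\bar\tau(\cdot+r)-\bar\tau\|^2\leq c\,\delta^2L_0/a .
\end{equation}
For \eqref{eq:dz}, the left hand side is at most $c\delta^2(L_{k-1}-L_k)/\dt$, and
the claim follows by averaging over $k$. For \eqref{eq:dd}, the steps with a bad arc
have total duration at most $c\delta\Theta^2L_0\to0$, by \eqref{eq:count}. In every
other step, \eqref{eq:entropy} with $\Phi=|w|$ and Lemma~\ref{lem:good} give
\[
L_{k-1}-L_k\geq\dt\sum_j\frac{\bar q_j+\bar q_{j+1}}{2\mu_j}
|\bar\tau_{j+1}-\bar\tau_j|^2
\geq c\dt\sum_j\frac{|\bar\tau_{j+1}-\bar\tau_j|^2}{\hat l_j}.
\]
The Cauchy--Schwarz inequality on each $B^*$ then yields the same bound as for
\eqref{eq:dz}, and hence the claim.

As in \eqref{eq:moll}, it follows from \eqref{eq:flat} that $G\bar\tau$ is bounded
in $H^1$ and that $\|G\bar\tau-\bar\tau\|\to0$. So, along a further subsequence,
$t_k\to t'$, and the constant speed parameterizations of $x_h^k$ converge in $H^1$
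to an immersed $H^2$--curve $z\sim y(\cdot,t')$. The local solution starting from
$z$ defines the same currents as $y$, and therefore has the same lengths at times
after $t'$. By continuity, $\lim L_k=L(z)=L(y(\cdot,t'))$. The lengths $L_m$ are
nonincreasing in $m$, so letting $a\to0$ we obtain
$\limsup L_m\leq L(y(\cdot,t))$.

With \eqref{eq:lsc} this proves the convergence of the lengths. It also shows that
$L(x)$ equals the mass of $[x]$. The image of $|x_\rho|\dd\rho$ under $x$ dominates
the variation measure of $[x]$, so the two measures coincide. Comparing their
supports gives $x(I)=y(I,t)$.
\end{proof}

\subsection{Optimality of the order}

\begin{proposition}\label{prop:sharp}
Let the partition be uniform and $\dt\leq1$. There is a smooth plane curve $x_0$ with
$L(x_0)=\Lambda=1$ for which both schemes satisfy
$\sup_m\A(x_h^m,S(t_m)x_0)\geq c\,(h+\sqrt{\dt})$.
\end{proposition}
\begin{proof}
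Let $x_0=r(\cos2\pi n\rho,\sin2\pi n\rho)$ with $r=1/(2\pi n)$. By
\eqref{eq:stokes}, $\A$ dominates the difference of the signed enclosed areas. If
$\sqrt{\dt}\leq8h$, we take $n=J$. Then $x_h^0$ is constant, and the error for $m=0$
is at least $n\pi r^2=h/(4\pi)$.

Otherwise we take $n=\lceil(\dt)^{-1/2}\rceil\leq J/4$. The circle vanishes at time
$r^2/2<\dt$, so $S(\dt)x_0=o$. Both \eqref{eq:dzn} and \eqref{eq:ddn} give
$x_h^1=(1+\dt/r^2)^{-1}x_h^0$, where $\dt/r^2\leq16\pi^2$. The signed area of
$x_h^0$ is $\frac J2r^2\sin(2\pi n/J)\geq2nr^2\geq\sqrt{\dt}/(4\pi^2)$. So the error
for $m=1$ is at least $c\sqrt{\dt}$.
\end{proof}

\begin{remark}
Proposition~\ref{prop:sharp} concerns bounds that are uniform for given $L(x_0)$ and
$\Lambda$. For a fixed smooth solution the rates are better, and we do not know
whether the logarithm in Theorem~\ref{thm:dd} is needed. Our proofs use discrete
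maximum principles, and they do not cover the Crank--Nicolson corrector of
\cite{DN}. However, any polygon may serve as $x_0$. One can therefore use that second
order method while the solution is smooth, and then continue with \eqref{eq:dd}. By
Proposition~\ref{prop:S}(a), the error in $\A$ from the first phase is simply added
to the bound of Theorem~\ref{thm:dd} for the second phase.
\end{remark}

\end{document}
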